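\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{te}{Theorem}
\newtheorem{lem}[te]{Lemma}
\newtheorem{pr}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{qu}[te]{Question}
\newtheorem{con}[te]{Conjecture}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Fc{{\mathcal F}}
\def\Dc{{\mathcal D}}

\begin{document}

\title[Diameter-free discrete restriction]{Diameter-free discrete restriction for real analytic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\Lambda(4)$ constant of any $N$ points on a compact real analytic surface with no planar piece equals, up to a factor $N^{o(1)}$, the largest $\Lambda(4)$ constant of a collinear subset. Nothing is assumed about the spacing of the points or about curvature, and the statement is false for smooth surfaces.
\end{abstract}
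\maketitle

\section{Background and the main result}

Let $A$ be a set of $N$ points in $\R^n$. Given coefficients $c_a\in\C$, we write
$$F(x)=\sum_{a\in A}c_ae^{2\pi i a\cdot x},\qquad \|F\|_4^4=\lim_{T\to\infty}\frac1{T^n}\int_{[0,T]^n}|F|^4.$$
We denote by $K(A)$ the smallest constant such that
$$\|F\|_4^4\le K(A)\Big(\sum_{a\in A}|c_a|^2\Big)^2$$
for all coefficients. Thus $K(A)^{1/4}$ is the $\Lambda(4)$ constant of $A$, and $1\le K(A)\le N$. When all $c_a$ equal $1$, the left hand side is the additive energy
$$E(A)=|\{(a,b,c,d)\in A^4:\;a-b=c-d\}|.$$

Bourgain and Demeter \cite{BD} deduced the following estimate from their decoupling theorem.

\begin{te}
\label{t1}
Let $S\subset\R^3$ be a smooth compact surface with positive Gaussian curvature. If $A\subset S$ is $\delta$-separated, then $K(A)\lesssim_\epsilon\delta^{-\epsilon}$.
\end{te}

Decoupling is now available for all smooth surfaces in $\R^3$, see \cite{LY} and \cite{GMO}. The loss in these theorems is measured by the scale $\delta$, which can be arbitrarily small in terms of $N$. An estimate whose loss depends only on $N$ is called \emph{diameter-free}.

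For the paraboloid, the bound $E(A)\lesssim N^2\log 2N$ follows from a theorem of Pach and Sharir \cite{PS}. The problem of finding such estimates on other manifolds was raised in \cite{BD}, and has recently seen decisive progress. Cushman, Demeter and Wu \cite{CDW} solved the analogous sixth moment problem for convex plane curves. Jing and Wu \cite{JW} proved that $E(A)\lesssim_\epsilon N^{2+\epsilon}$ when $A$ lies on an irreducible nonplanar algebraic surface in $\R^3$ and does not concentrate on lines. Further results for algebraic varieties are in \cite{Hu}.

The last two papers use bounds on degrees, which have no counterpart for a transcendental surface. In particular, polynomial partitioning breaks down in that setting: the number of zeros of a polynomial on a fixed analytic curve may grow arbitrarily fast with the degree, see \cite{BLN}.

Lines are a genuine obstruction, since $K(A)\ge K(A\cap L)$ for each line $L$. But a line may carry many points and still be harmless, for instance if these points form a geometric progression. This suggests the following form of the problem.

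\begin{qu}
\label{q}
Let $S$ be a compact real analytic surface with no planar piece, and let $A\subset S$. Is $K(A)$ within a factor $N^{o(1)}$ of $\max_LK(A\cap L)$?
\end{qu}

We will see that the answer is yes, for a larger class of surfaces. Fix an o-minimal expansion of the real field, and call a set \emph{definable} if it is definable in this structure. The main example is $\R_{\rm an,exp}$, see \cite{DM}. Its definable sets include all compact real analytic surfaces, all real algebraic surfaces, and the graphs of functions built from the field operations, $\exp$ and $\log$. We say that $S$ has \emph{no planar piece} if it meets each two dimensional plane in a set of dimension at most one.

\begin{te}[Main result]
\label{main}
Let $S\subset\R^n$ be a definable set of dimension at most two, with no planar piece. There is $C=C(S)$ such that for each set $A$ of $N\ge2$ points on $S$
$$\max_LK(A\cap L)\le K(A)\le e^{C\sqrt{\log N}}\max_LK(A\cap L),$$
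where $L$ ranges over the lines in $\R^n$.
\end{te}

The surface may be singular or unbounded. As far as we know, this precise dependence on the collinear subsets is new for algebraic surfaces too.

If $S$ contains no line segment, then it meets each line in $O(1)$ points, by property (O2) below. We thus get the following consequence.

\begin{co}
\label{cor}
Let $S\subset\R^n$ be a definable set of dimension at most two containing no line segment. Then each set $A$ of $N$ points on $S$ satisfies
$$K(A)\lesssim_\epsilon N^\epsilon,\qquad E(A)\lesssim_\epsilon N^{2+\epsilon},\qquad |A\pm A|\gtrsim_\epsilon N^{2-\epsilon}.$$
\end{co}

A typical example is the graph of the dispersion relation for water waves of finite depth,
$$\omega(\xi)=\sqrt{|\xi|\tanh|\xi|},\qquad \xi\in\R^2.$$
A segment on this graph would force $\tanh$ to be an algebraic function on some interval. So any $N$ wave vectors form at most $N^{2+o(1)}$ resonant quartets.

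\medskip

The proof is an induction on the number of points. The scheme, in which one first localizes pairs of points to small cells and then exploits the small overlap of the difference sets of these cells, comes from \cite{CDW}. The curves $S\cap(S+h)$ that we work with are also used in \cite{JW}. Our cells are produced by Matou\v{s}ek's reweighting argument \cite{Ma}, applied to the cuttings of Chernikov, Galvin and Starchenko \cite{CGS}. They may overlap, and we arrange them in an ordered list so that a partition and its translate can be controlled simultaneously.

\medskip

We close this section by removing the coefficients. For a nonempty finite set $B$ let $e(B)=E(B)/|B|^2$, so that $1\le e(B)\le K(B)\le|B|$. If $B$ is the disjoint union of nonempty sets $B_1,\ldots,B_t$, then the triangle inequality for $\|\cdot\|_4$ and the Cauchy--Schwarz inequality give
\begin{equation}
\label{tri}
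e(B)\le t^2\max_je(B_j).
\end{equation}
From now on we fix $S$ and $A$ as in Theorem \ref{main}, and implicit constants may depend on $S$. Let $\kappa$ be the largest value of $e(B)$ over the collinear sets $B\subset A$. Note that $1\le\kappa\le\max_LK(A\cap L)$. We will prove that
\begin{equation}
\label{goal}
e(B)\le e^{C\sqrt{\log N}}\kappa\qquad\text{for each nonempty }B\subset A.
\end{equation}

To see that this suffices, call $\Lambda$ the right hand side of \eqref{goal} and assume that $\sum|c_a|^2=1$. The terms with $|c_a|\le1/N$ contribute at most $1$ to $\|F\|_4$. The other terms fall into $O(\log N)$ sets $A_j=\{a:\,2^{-j-1}<|c_a|\le2^{-j},\ |c_a|>1/N\}$. The corresponding parts $F_j$ of $F$ satisfy
$$\|F_j\|_4^4\le2^{-4j}E(A_j)\le\Lambda(2^{-2j}|A_j|)^2\le16\Lambda.$$
Hence $K(A)\lesssim\Lambda(\log N)^4$, and Theorem \ref{main} follows.

\section{A case analysis based on translations}

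We recall the facts about definable sets that we need. They can be found in \cite[Chapters 3, 4 and 7]{vdD}. A \emph{definable family} is the family of fibers of a single definable set.

\smallskip

(O1) A definable set is a finite disjoint union of definable $C^2$ cells. After permuting the coordinates, a cell of dimension $d$ is the graph of a $C^2$ map on a connected open subset of $\R^d$. For the members of a definable family, the number of cells is bounded and the cells can be taken from a definable family.

\smallskip

(O2) The members of a definable family have a bounded number of connected components, and these are definable.

\smallskip

(O3) A definable subset of $\R^2$ with empty interior has dimension at most one. So does the image of a definable $C^1$ map of rank one. A definable function of one variable is continuous outside a finite set.

\smallskip

By (O1) and \eqref{tri}, it is enough to prove \eqref{goal} when $B$ lies in one cell of $S$. Consider a cell of dimension two,
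$$\{(\xi,g(\xi)):\;\xi\in U\},\qquad g:U\to\R^{n-2},$$
with $U\subset\R^2$ open. We call $\xi\in U$ \emph{cylindrical} if there is $v\in\R^2\setminus\{0\}$ such that the derivative $\partial_vg$ is constant near $\xi$. The cylindrical points form a definable open set $Z$.

The direction $v$ is unique up to scaling, as otherwise $g$ would be affine near $\xi$ and $S$ would have a planar piece. It follows that the direction of $w=(v,\partial_vg)$ is constant on each of the finitely many components of $Z$.

Away from $Z$, the surface has few local translation symmetries. Let us write $\xi\sim\zeta$ if
\begin{equation}
\label{germ}
g(\zeta+\eta)-g(\zeta)=g(\xi+\eta)-g(\xi)
\end{equation}
for all sufficiently small $\eta\in\R^2$. This is a definable equivalence relation on $U$, and it preserves $Z$.

\begin{lem}
\label{finite}
Each $\xi\in U\setminus Z$ is equivalent to $O(1)$ points.
\end{lem}

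\begin{proof}
By (O2) it suffices to show that the class of $\xi$ is finite. If it is not, then by (O1) it contains a definable $C^1$ arc $\zeta(t)$ with $\zeta'(t)\ne0$. Let $\rho(t)>0$ be the supremum of those $\rho\le1$ such that \eqref{germ} makes sense and holds for $\zeta=\zeta(t)$ and all $|\eta|<\rho$. By (O3), there is $\rho_0>0$ with $\rho(t)\ge\rho_0$ on some open interval. Differentiating \eqref{germ} in $t$ on this interval, we get
$$Dg(\zeta(t)+\eta)\zeta'(t)=Dg(\zeta(t))\zeta'(t),\qquad|\eta|<\rho_0.$$
So $\zeta(t)$ is cylindrical, and then so is $\xi$. This is a contradiction.
\end{proof}

Using \eqref{tri} once more, we are left with three possibilities.

\medskip

\textbf{Case 1.} The set $B$ lies on a cell of dimension at most one.

\medskip

\textbf{Case 2.} The set $B$ lies on the graph of $g$ over a component of $Z$. This graph is part of a cylinder. The first two cases involve no loss in $N$, and are treated in Section \ref{s3}.

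\medskip

\textbf{Case 3.} The set $B$ lies on the graph of $g$ over $U\setminus Z$. This is the main case. It covers spheres and tori, and also ruled surfaces such as the cone and the helicoid. It is treated in Section \ref{s4}.

\section{Curves and cylinders}
\label{s3}

We call a subset of $\R^n$ a \emph{Sidon set} if each solution of $a-b=c-d$ in this set satisfies $a=b$ or $a=c$. Finite Sidon sets have $e\le2$. The next lemma settles Case 1, with a uniformity that will be needed later.

\begin{lem}
\label{curves}
Let $\Gamma$ range over a definable family of subsets of $\R^n$ of dimension at most one. Then $\Gamma$ is a disjoint union of $O(1)$ pieces, each of which is either collinear or Sidon. Consequently
$$e(B)\lesssim\kappa\qquad\text{for each nonempty }B\subset A\cap\Gamma.$$
The implicit constants depend only on the family.
\end{lem}

\begin{proof}
By (O1), $\Gamma$ consists of $O(1)$ points and $C^2$ arcs $\gamma(t)=(\gamma_1(t),\ldots,\gamma_n(t))$, where one of the coordinates equals $t$. We cut each arc at the endpoints of the components of the sets $\{\gamma_i''=0\}$. By (O2) this produces $O(1)$ points and open subarcs.

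On each subarc, either all $\gamma_i''$ vanish identically or some $\gamma_i''$ has no zeros. In the first situation the subarc is a segment. In the second, the function $t\mapsto\gamma_i(t+u)-\gamma_i(t)$ is strictly monotone for each $u\ne0$, so the subarc is Sidon. The bound for $e(B)$ follows from \eqref{tri}.
\end{proof}

We turn to Case 2. Let $\Sigma$ be the graph of $g$ over a component of $Z$, and let $\pi$ be the orthogonal projection along the corresponding vector $w$. Since $w$ is everywhere tangent to $\Sigma$, (O3) shows that $\pi(\Sigma)$ has dimension at most one. We split $\pi(\Sigma)$ as in Lemma \ref{curves}. By \eqref{tri} we may assume that $\pi(B)$ lies in a single piece.

If this piece is collinear, then $B$ lies in the intersection of $S$ with a plane. This intersection has dimension at most one, so Lemma \ref{curves} applies.

Suppose that the piece is Sidon. Write $B=\bigcup_\ell B_\ell$, where the $B_\ell$ are the nonempty intersections of $B$ with lines parallel to $w$. Let $\nu_\ell(h)$ be the number of pairs in $B_\ell\times B_\ell$ with difference $h$. Each solution of $a-b=c-d$ in $B$ satisfies either $\pi(a)=\pi(b)$ and $\pi(c)=\pi(d)$, or $\pi(a)=\pi(c)$ and $\pi(b)=\pi(d)$. Interchanging $b$ and $c$ exchanges these alternatives. By Minkowski's inequality,
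$$E(B)\le2\sum_h\Big(\sum_\ell\nu_\ell(h)\Big)^2\le2\Big(\sum_\ell E(B_\ell)^{1/2}\Big)^2\le2\kappa|B|^2.$$
This proves \eqref{goal} in Case 2.

\section{The non-cylindrical case}
\label{s4}

We first construct the partition. A set $\Gamma$ is said to \emph{cross} a set $\Delta$ if both $\Delta\cap\Gamma$ and $\Delta\setminus\Gamma$ are nonempty. We will use the planar cutting lemma from \cite{CGS}.

\begin{te}
\label{cut}
For each definable family $\Fc$ of subsets of $\R^2$ there are a definable family $\Dc_0$ and a constant $C_0$ with the following property. Given $\Gamma_1,\ldots,\Gamma_m\in\Fc$ and $1<t<m$, the plane can be covered by at most $C_0t^2$ members of $\Dc_0$, each of which is crossed by $\Gamma_i$ for at most $m/t$ indices $i$.
\end{te}

Repetitions among the $\Gamma_i$ are allowed, as one sees by adding a dummy parameter to the family. Repeating the whole list many times also removes the restriction $t<m$.

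\begin{lem}
\label{part}
For each definable family $\Fc$ of subsets of $\R^2$ there is a definable family $\Dc$ with the following property. Let $P\subset\R^2$ and $\Fc_0\subset\Fc$ be finite and nonempty, and let $s\ge1$ be an integer. Then there are $\Delta_1,\ldots,\Delta_J\in\Dc$, with $\Delta_J=\R^2$, such that

(i) the set $P_i=(P\cap\Delta_i)\setminus\bigcup_{j<i}\Delta_j$ has exactly $s$ points if $i<J$, and at most $s$ points if $i=J$,

(ii) each member of $\Fc_0$ crosses $O(1+\sqrt{|P|/s}+\log|\Fc_0|)$ of the sets $\Delta_i$.

\noindent The implicit constant depends only on $\Fc$.
\end{lem}

\begin{proof}
We choose the $\Delta_i$ one at a time. At each stage, a member of $\Fc_0$ that crosses $k$ of the sets chosen so far is given the weight $2^k$. Let $Q$ consist of the points of $P$ not yet covered. If $|Q|\le s$, we choose $\R^2$ and stop.

Otherwise let $t=(|Q|/(C_0s))^{1/2}$. If $t>1$, we apply Theorem \ref{cut} to $\Fc_0$, with each set repeated according to its weight. This covers the plane by at most $|Q|/s$ sets. One of them, call it $X$, contains at least $s$ points of $Q$, and the members of $\Fc_0$ crossing $X$ carry at most a fraction $1/t$ of the total weight. If $t\le1$, both properties hold trivially for $X=\R^2$.

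The next set $\Delta_i$ is the intersection of $X$ with a half-plane, chosen so that $\Delta_i$ contains exactly $s$ points of $Q$. Such intersections range over a definable family. A set crossing $\Delta_i$ also crosses $X$, so the total weight is multiplied by at most $1+1/t$.

The ratio $|Q|/s$ starts at $|P|/s$, drops by one at each step, and exceeds one as long as the process continues. Hence the sum of the numbers $1/t$ is $O(\sqrt{|P|/s})$. If a member of $\Fc_0$ crosses $k$ of the sets $\Delta_1,\ldots,\Delta_{J-1}$, then
$$2^k\le|\Fc_0|\,e^{O(\sqrt{|P|/s})}.$$
This proves (ii).
\end{proof}

We now return to the graph of $g$. For $h=(h',h'')\in\R^2\times\R^{n-2}$ let
$$X_h=\{\xi\in U:\;\xi+h'\in U,\;\;g(\xi+h')-g(\xi)=h''\},\qquad\Gamma_h=X_h\setminus\operatorname{int}X_h.$$
The sets $\Gamma_h$ form a definable family $\Fc$, and by (O3) they have dimension at most one. Note that
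\begin{equation}
\label{shift}
\Gamma_h+h'=\Gamma_{-h}.
\end{equation}
Also, a point $\xi\in X_h$ is interior to $X_h$ exactly when $\xi\sim\xi+h'$.

Let $A_*$ be the part of $A$ that lies on the graph of $g$ over $U\setminus Z$. We identify its points with their projections to $U$, but differences and energies are always computed in $\R^n$. For $M\ge1$ define
$$f(M)=\max\{e(B):\;B\subset A_*,\;\;1\le|B|\le M\},$$
and fix the parameter
$$R=\lceil e^{\sqrt{\log N}}\rceil\ge\log N.$$

\begin{pr}
\label{rec}
There is $C_1=C_1(S)$ such that for all $M\ge R^2$
$$f(M)\le C_1\big(\kappa R^2+f(M/R^2)\big).$$
\end{pr}

\begin{proof}
Let $B\subset A_*$ with $|B|\le M$. Since $e(B)\le|B|$ and $f$ is nondecreasing, we may assume that $|B|=M\ge R^2$.

We first discard the rich curves. As long as some $\Gamma_h$ contains more than $M/R$ of the remaining points of $B$, we remove these points. This happens at most $R$ times. Let $P$ be what is left, so that
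\begin{equation}
\label{poor}
|P\cap\Gamma_h|\le M/R\qquad\text{for all }h.
\end{equation}
The graphs of $g$ over the sets $\Gamma_h$ form a definable family of dimension at most one. By Lemma \ref{curves} and \eqref{tri},
\begin{equation}
\label{rich}
E(B\setminus P)\lesssim\kappa R^2M^2.
\end{equation}

We may assume that $P$ is nonempty. Apply Lemma \ref{part} with
$$s=\lfloor M/R^2\rfloor\ge M/(2R^2),\qquad\Fc_0=\{\Gamma_h:\;h\in P-P\}.$$
Since $|\Fc_0|\le N^2$, each $\Gamma_h\in\Fc_0$ crosses $O(R)$ of the sets $\Delta_i$. If $\Gamma_h$ contains $\Delta_i$ then it contains $P_i$, and by \eqref{poor} this can happen for at most $2R+1$ indices. Therefore each $\Gamma_h\in\Fc_0$ \emph{meets} only $O(R)$ of the sets $\Delta_i$.

For $\xi\in\R^2$ let $\iota(\xi)$ be the smallest $i$ with $\xi\in\Delta_i$. Thus $P_i=\{\xi\in P:\;\iota(\xi)=i\}$. We claim that for each $h\in P-P$
\begin{equation}
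\label{overlay}
|\{(\iota(\xi),\iota(\xi+h')):\;\xi\in\Gamma_h\}|\lesssim R.
\end{equation}
Indeed, by (O1) the set $\Gamma_h$ consists of $O(1)$ points and arcs, taken from a definable family. By the previous paragraph and \eqref{shift}, only $O(R)$ of the sets $\Delta_i$ and $\Delta_j-h'$ meet $\Gamma_h$. By (O2), each of them meets each arc in $O(1)$ points and subarcs. These points, together with the endpoints of the subarcs, divide $\Gamma_h$ into $O(R)$ points and open arcs. On each of these pieces, membership in every $\Delta_i$ and every $\Delta_j-h'$ is constant. So both $\iota(\xi)$ and $\iota(\xi+h')$ are constant there, which proves \eqref{overlay}.

Call a pair $(a,b)\in P\times P$ \emph{special} if $a\sim b$. In particular, the diagonal pairs are special. Let $\sigma(h)$ be the number of special pairs with $b-a=h$. We have $\sigma(h)\le M$, while $\sum_h\sigma(h)\lesssim M$ by Lemma \ref{finite}. Hence
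\begin{equation}
\label{special}
\sum_h\sigma(h)^2\lesssim M^2.
\end{equation}
Let $\nu_{ij}(h)$ be the number of pairs $(a,b)\in P_i\times P_j$ with $b-a=h$, and let $\nu_{ij}'(h)$ count those among them that are not special. The first point of a pair of the latter kind lies in $\Gamma_h$. So \eqref{overlay} shows that for each $h$, at most $O(R)$ of the numbers $\nu'_{ij}(h)$ are nonzero.

We will use this twice. First, the Cauchy--Schwarz inequality and \eqref{special} give
\begin{equation}
\label{first}
E(P)=\sum_h\Big(\sigma(h)+\sum_{i,j}\nu'_{ij}(h)\Big)^2\lesssim M^2+R\sum_{i,j}\sum_h\nu_{ij}(h)^2.
\end{equation}
The inner sum counts the points $a,b\in P_i$ and $c,d\in P_j$ with $c-a=d-b$. Rewriting this equation as $b-a=d-c$, we find that
$$\sum_h\nu_{ij}(h)^2=\sum_h\nu_{ii}(h)\nu_{jj}(h).$$
We sum over $i$ and $j$, and apply the Cauchy--Schwarz inequality and \eqref{special} a second time:
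\begin{align}
\sum_{i,j}\sum_h\nu_{ij}(h)^2=\sum_h\Big(\sum_i\nu_{ii}(h)\Big)^2&\le\sum_h\Big(\sigma(h)+\sum_i\nu'_{ii}(h)\Big)^2\notag\\
&\lesssim M^2+R\sum_iE(P_i).\label{second}
\end{align}
Finally, since $|P_i|\le M/R^2$,
$$\sum_iE(P_i)\le f(M/R^2)\sum_i|P_i|^2\le f(M/R^2)\frac{M^2}{R^2}.$$
Together with \eqref{first} and \eqref{second}, this shows that
$$E(P)\lesssim\big(R+f(M/R^2)\big)M^2.$$
The proposition follows from this bound, from \eqref{rich}, and from the triangle inequality $E(B)^{1/4}\le E(P)^{1/4}+E(B\setminus P)^{1/4}$.
\end{proof}

We iterate Proposition \ref{rec}, starting with $M=N$, until $M$ drops below $R^2$. At that point we use the trivial bound $f(M)\le M$. The number of steps is at most
$$\frac{\log N}{2\log R}\le\sqrt{\log N}.$$
Taking $C_1\ge2$, we conclude that
$$f(N)\lesssim C_1^{\sqrt{\log N}}R^2\kappa\le e^{C\sqrt{\log N}}\kappa.$$
This proves \eqref{goal} in Case 3, and completes the proof of Theorem \ref{main}.

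\section{Final remarks}

The exponent $4$ and the dimension $2$ in Theorem \ref{main} cannot be increased. Consider the sets
$$T_{d,Q}=\{(x,|x|^2):\;x\in\{1,\ldots,Q\}^d\}\subset\R^{d+1},$$
which have $N=Q^d$ points, no three of them collinear. When $d=2$, the exponential sum with coefficients $1$ has size $\sim N$ on a fraction $\gtrsim N^{-2}$ of the torus. So its $L^p$ norm exceeds $N^{1/2}$ by a power of $N$ for each $p>4$. For general $d$ we have $|T_{d,Q}+T_{d,Q}|\lesssim_dQ^{d+2}$, and hence
\begin{equation}
\label{lower}
E(T_{d,Q})\gtrsim_dN^{3-\frac2d}.
\end{equation}
Thus the theorem fails on the three dimensional paraboloid.

Some rigidity of the surface is also necessary. Each quasianalytic Denjoy--Carleman class generates an o-minimal structure, see \cite{RSW}, so Theorem \ref{main} applies to compact surfaces of such a class. Smoothness alone is not enough, even when the curvature does not vanish.

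\begin{pr}
There is $\psi\in C^\infty(\R)$ such that the surface
$$\{(\xi_1,\xi_2,\xi_1\xi_2+\psi(\xi_1)):\;|\xi_1|,|\xi_2|\le1\},$$
which has negative Gaussian curvature, contains finite sets $A_j$ with no three collinear points, $|A_j|\to\infty$ and $E(A_j)\ge|A_j|^{3-\frac1j}$.
\end{pr}

\begin{proof}
We use generic projections, as in \cite{EFPR}. A generic linear map from $\R^{d+1}$ to $\R^2$ sends $T_{d,Q}$ to a set with distinct first coordinates and no three collinear points. It does not decrease the energy. Taking $d=3j$ and $Q$ large in \eqref{lower}, we obtain planar sets $T_j$ with these two properties, with $|T_j|\to\infty$ and $E(T_j)\ge|T_j|^{3-1/j}$.

After an affine map, the first coordinates of $T_j$ lie in $I_j=(2^{-j-1},2^{-j})$ and the second coordinates lie in $[-1,1]$. Choose $u_j\in C_c^\infty(I_j)$ with $u_j(x)=-xy$ for all $(x,y)\in T_j$. If $\epsilon_j\in(0,1)$ decreases fast enough, then $\psi=\sum_j\epsilon_ju_j$ is smooth. The sets
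$$A_j=\{(x,\epsilon_jy,0):\;(x,y)\in T_j\}$$
lie on the surface and have the required properties. The Hessian determinant of $\xi_1\xi_2+\psi(\xi_1)$ equals $-1$.
\end{proof}

Our argument does not reach manifolds of higher dimension. It uses cuttings of optimal size in the plane, and the proof of \eqref{overlay} relies on the fact that $\Gamma_h$ is one dimensional. We expect the examples in \eqref{lower} to be extremal.

\begin{con}
Let $S\subset\R^n$ be a definable set of dimension $d\ge2$ containing no line segment. Then each set $A$ of $N$ points on $S$ satisfies
$$E(A)\lesssim_\epsilon N^{3-\frac2d+\epsilon}.$$
\end{con}

Corollary \ref{cor} settles the case $d=2$.

\begin{thebibliography}{99}

\bibitem{BLN} S. Basu, A. Lerario and A. Natarajan, \emph{Zeroes of polynomials on definable hypersurfaces: pathologies exist, but they are rare}, Q. J. Math. 70 (2019), 1397--1409.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

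\bibitem{CGS} A. Chernikov, D. Galvin and S. Starchenko, \emph{Cutting lemma and Zarankiewicz's problem in distal structures}, Selecta Math. 26 (2020), Paper No. 25.

\bibitem{CDW} A. Cushman, C. Demeter and S. Wu, \emph{Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Series 248, Cambridge University Press, 1998.

\bibitem{DM} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994), 19--56.

\bibitem{EFPR} P. Erd\H{o}s, Z. F\"uredi, J. Pach and I. Z. Ruzsa, \emph{The grid revisited}, Discrete Math. 111 (1993), 189--196.

\bibitem{GMO} L. Guth, D. Maldague and C. Oh, \emph{$l^2$ decoupling theorem for surfaces in $\R^3$}, arXiv:2403.18431.

\bibitem{Hu} X. Hu, \emph{Complexity-sensitive additive energy and off-diagonal Young inequalities on bounded-degree algebraic varieties}, arXiv:2608.18956.

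\bibitem{JW} Y. Jing and S. Wu, \emph{Near diagonal additive energy bound for points on algebraic surfaces}, arXiv:2608.14467.

\bibitem{LY} J. Li and T. Yang, \emph{Decoupling for smooth surfaces in $\R^3$}, arXiv:2110.08441.

\bibitem{Ma} J. Matou\v{s}ek, \emph{Efficient partition trees}, Discrete Comput. Geom. 8 (1992), 315--334.

\bibitem{PS} J. Pach and M. Sharir, \emph{Repeated angles in the plane and related problems}, J. Combin. Theory Ser. A 59 (1992), 12--22.

\bibitem{RSW} J.-P. Rolin, P. Speissegger and A. J. Wilkie, \emph{Quasianalytic Denjoy--Carleman classes and o-minimality}, J. Amer. Math. Soc. 16 (2003), 751--777.

\end{thebibliography}

\end{document}
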